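\documentclass[oneside,a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage[width=15.2cm, height=22cm]{geometry}

\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}

\newtheorem{property}{Property}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title[Guillotine cutting of disjoint rectangles and floorplans]
{Guillotine cutting of disjoint rectangles\\ and floorplans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  It is shown that, among any $n$ disjoint axis-parallel rectangles,
  $\Omega(n/\log^* n)$ can be cut apart intact by guillotine cuts,
  and that this order of magnitude is best possible. This disproves
  the conjecture of Pach and Tardos that a constant fraction can
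  always be saved, and improves on their lower bound
  $\Omega(n/\log n)$. The upper bound remains valid when slanted cuts
  are allowed and the rectangles are required to tile a box.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{packing} is a finite family of pairwise disjoint rectangles,
all rectangles being open, bounded and axis-parallel. A line
\emph{splits} a packing if it meets no member and has members on both
sides. A packing is \emph{separable} if each of its subfamilies with
at least two members is split by a line, and it is \emph{guillotine}
if these lines can be taken horizontal or vertical. Equivalently, the
rectangles are drawn on a sheet of glass, and they can be brought
intact onto distinct pieces by straight cuts, each running across one
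whole piece. Such cuts occur in stock cutting, in binary space
partitions~\cite{PY90,PY92}, and in approximation algorithms for
geometric packing problems~\cite{Abed,Mitchell}.

\smallskip

This article is concerned with the number of rectangles that can be
saved when the packing is not separable. Let $s(\cR)$ and $g(\cR)$ be
the largest sizes of a separable subfamily and of a guillotine
subfamily of a packing $\cR$, and let $s(n)$ and $g(n)$ be their minima
over packings of $n$ rectangles. Answering a question of Urrutia, Pach
and Tardos~\cite{PaTa} showed that one cannot always save a constant
fraction of a family of disjoint convex sets. For rectangles they
proved that $\Omega(n/\log n)$ members can be saved, and raised the
possibility of a linear bound. This is now known as the
\emph{Pach--Tardos conjecture}; it is usually stated in the form
$g(n)=\Omega(n)$, see~\cite{Abed,KhPi,Mitchell}.

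\smallskip

Our main result, Theorem~\ref{theo:main}, gives the order of both
functions. We write $\log^* n$ for the number of times $\log_2$ has to
be applied to $n$ to reach a value at most~$1$.

\begin{theorem}\label{theo:main}
  There are constants $c,C>0$ such that, for all $n\geq 2$,
  \[
    c\,\frac{n}{\log^* n} ~\leq~ g(n) ~\leq~ s(n) ~\leq~
    C\,\frac{n}{\log^* n}.
  \]
  In particular the Pach--Tardos conjecture is false, whether the cuts
  are axis-parallel or arbitrary.
\end{theorem}

A largest guillotine subfamily of $n$ possibly overlapping rectangles
can be found in polynomial time by dynamic programming~\cite{Abed}.
Theorem~\ref{theo:main} thus shows that the worst-case approximation
ratio of this algorithm, for the maximum independent set of
rectangles, is $\Theta(\log^* n)$.

\medskip

Our second result is that the upper bound does not depend on leaving
empty space between the rectangles. A \emph{floorplan} is a packing
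whose closures tile a closed rectangle.

\begin{theorem}\label{theo:floor}
  There is a constant $C$ such that, for all $n\geq 2$, some floorplan
  $\cR$ with $n$ rectangles satisfies $s(\cR)\leq Cn/\log^* n$.
\end{theorem}

No attempt is made to optimize the constants. The lower bound is
proved for the number of rectangles only, and we do not know whether it
extends to rectangles with arbitrary weights.

\subsubsection*{Related work.}
Abed et al.~\cite{Abed} proved the conjecture for squares, and gave
packings in which axis-parallel cuts save at most $n/2+o(n)$ members.
Khan and Pittu~\cite{KhPi} improved the constant for squares and
treated further classes of rectangles. To our knowledge, neither a
general lower bound of larger order than $n/\log n$ nor a sublinear
upper bound was previously available. A constant fraction can be saved
if the cuts may have a bounded number of bends, as shown by
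Mitchell~\cite{Mitchell} and by G\'alvez et al.~\cite{Galvez}; by
Theorem~\ref{theo:main} the bends are necessary.

Our encoding of rectangles resembles the method used by Fusy, Poulalhon and
Schaeffer~\cite{FPS} to count plane bipolar orientations. They pass to
a \emph{separating decomposition}, where each inner vertex has one
outgoing edge in each of two colors, and they record in binary words
the edges met along a traversal. Our encoding is based on a sparse
subfamily of the packing, the traversals being supplied by the other
rectangles. Their lattice paths and counting formula are not needed.
We combine it with three classical tools: random sampling in the manner
of Clarkson and Shor~\cite{ClSh}, cutting in random order as in
Paterson and Yao~\cite{PY90}, and binary partitions of linear size for
rectangles~\cite{PY92,dAF}. Samples whose sizes are governed by
iterated logarithms appear in Seidel's trapezoidation
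algorithm~\cite{Seidel}. Recursive constructions based on cyclically
blocking objects were used, for segments of many directions, by Pach
and Tardos~\cite{PaTa} and by T\'oth~\cite{Toth}.

\subsubsection*{The main steps of the proof.}
We begin (Section~\ref{sec:reduce}) by encoding rectangles by words,
which gathers a constant fraction of them into long \emph{rows} lying
in disjoint boxes. A vertical cut does little harm to a row. Next
(Section~\ref{sec:extract}) we show that a system of rows can be
replaced by one with far fewer rows, at the cost of six guillotine
families and a small error term; nothing is left after $\log^* n+2$
replacements. For the upper bound (Section~\ref{sec:construct}), we
place exponentially stretched copies of a packing above and below a new
row, in such a way that saving the row sacrifices half of the copies.
The resulting packings are completed into floorplans in
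Section~\ref{sec:floor}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to cutting a system of rows}\label{sec:reduce}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The two projections of a rectangle are called its \emph{$x$-range} and
its \emph{$y$-range}. A packing is \emph{generic} if no two sides of
its members lie on a common line. Moving all sides inwards by
sufficiently small amounts does not change which ranges are disjoint,
nor the order of disjoint ranges, hence does not change the guillotine
subfamilies. For the lower bound we may therefore fix a generic packing
$\cR$ of $n$ rectangles, with closures inside a large rectangle $Z_0$.

The \emph{box} of a non-empty subfamily is the smallest rectangle
containing its members. A \emph{row} is a non-empty subfamily of $\cR$
such that each vertical line meets at most $6$ of its members. A
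\emph{system of rows} is a collection of rows with pairwise disjoint
boxes, and its \emph{size} is the total number of rectangles in these
rows. Notice that the boxes of a system form a generic packing.

\subsection{From a packing to a separating decomposition}
\label{sec:frame}
Let $\cS$ be a generic packing with closures in $Z_0$. From each upper
corner of each member, draw a \emph{red ray} upwards until it reaches
a member of $\cS$ or the boundary of $Z_0$. From each lower corner,
draw a \emph{blue ray} downwards in the same way. A vertical side of a
member, together with its two rays, is a \emph{wall}. The resulting
figure is the usual vertical decomposition; we call it the
\emph{frame} of $\cS$, see Figure~\ref{fig:frame}. The components of
$Z_0$ that remain after removing the closed members and the walls have
no reflex corner, so they are rectangles. We call them \emph{cells}.

\begin{figure}[ht]
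  \centering
  \begin{tikzpicture}[scale=.7]
    \draw (0,0) rectangle (8,5);
    \draw[fill=gray!45] (1,1) rectangle (4,1.8);
    \draw[fill=gray!45] (3,3.2) rectangle (6.5,4);
    \draw[fill=gray!10] (2,2.3) rectangle (7.3,2.7);
    \draw[red,dashed,thick,->] (1,1.8) -- (1,5);
    \draw[red,dashed,thick,->] (4,1.8) -- (4,3.2);
    \draw[red,dashed,thick,->] (3,4) -- (3,5);
    \draw[red,dashed,thick,->] (6.5,4) -- (6.5,5);
    \draw[blue,thick,->] (1,1) -- (1,0);
    \draw[blue,thick,->] (4,1) -- (4,0);
    \draw[blue,thick,->] (3,3.2) -- (3,1.8);
    \draw[blue,thick,->] (6.5,3.2) -- (6.5,0);
  \end{tikzpicture}
  \caption{The frame of the two dark rectangles (red rays are dashed).
  The word of the light rectangle is $\mathsf{brb}$.}
  \label{fig:frame}
\end{figure}

Take a black vertex for each member of $\cS$ and each horizontal side
of $Z_0$, and a white vertex for each wall and each vertical side of
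$Z_0$. Contacts give oriented and colored edges, as follows:
\begin{itemize}
\item a white vertex has a blue edge to the black vertex at its lower
  end, and a red edge to the one at its upper end;
\item a member of $\cS$ has a blue edge to its left wall, and a red
  edge to its right wall.
\end{itemize}
This planar map is connected, since the blue edges lead down to the
bottom of $Z_0$. Its inner faces are the cells, and they are
quadrangles. It is a separating decomposition in the sense
of~\cite{FPS} (see~\cite{FOP} for the link with contacts of segments),
and the corresponding plane bipolar orientation records vertical
visibility between the black vertices. There are $3|\cS|+4$ vertices
and $6|\cS|+4$ edges. Using Euler's formula, and the fact that each
vertical side of a cell lies along a single white vertex, we obtain:

\begin{property}\label{prop:frame}
  The frame has $3|\cS|+1$ cells. Each ray borders exactly one cell on
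  its left and one on its right. Each vertical side of a cell contains
  at most one ray of each color.
\end{property}

\subsection{Encoding a rectangle by a word}
Assume now that $\cS\subseteq\cR$, and let $R\in\cR\setminus\cS$. The
rays meeting $R$ cross it completely, and divide it into slices lying in
cells $C_0,\ldots,C_h$, from left to right. The \emph{word} of $R$ is
the sequence of colors of these $h$ rays, written on the alphabet
$\{\mathsf{r},\mathsf{b}\}$. The \emph{code} of $R$ consists of its
word and of its first cell $C_0$. Rectangles with the same code form a
\emph{class}, and the \emph{length} of the class is that of the word.

\begin{lemma}\label{lem:classes}
  There are at most $2^{\ell+1}(3|\cS|+1)$ classes of length at most
  $\ell$. The box of each of them meets the boxes of fewer than
  $(\ell+1)^2\,2^{\ell+1}$ others among them.
\end{lemma}

\begin{proof}
  The first bound counts the possible codes. By
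  Property~\ref{prop:frame}, the sequence $C_0,\ldots,C_h$ is
  determined by the word together with any one position $i$ and the
  cell $C_i$. So all members of a class visit the same cells, and a
  given cell is visited by at most $(\ell+1)2^{\ell+1}$ classes of
  length at most $\ell$.

  The $y$-range of a member of the class lies in the $y$-range of each
  $C_i$, and its $x$-range lies between the left side of $C_0$ and the
  right side of $C_h$. The same then holds for the box of the class,
  which is therefore covered by the closures of $C_0,\ldots,C_h$. Hence
  two classes whose boxes meet visit a common cell, and the second
  bound follows.
\end{proof}

\subsection{From words to rows}
When $\cS$ is a sparse random sample, most words are short, so that
many rectangles have to share their code.

\begin{proposition}\label{prop:rows}
  For each integer $K\geq 1$ there is $\varepsilon>0$ such that any
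  generic packing of $n\geq 1/\varepsilon$ rectangles contains,
  possibly after exchanging the two axes, a system of at least
  $\varepsilon n$ rows with $K$ rectangles each.
\end{proposition}

\begin{proof}
  Let $r=2^{72}K^2$ and assume $n\geq r$. Put each member of $\cR$ in
  $\cS$ independently with probability $1/r$. In any fixed list of
  rectangles, the expected number of those that precede all sampled
  ones is at most $r-1$. Applying this to the rectangles met by the
  vertical half-line from each corner, we see that the expected total
  length of the words is at most $4(n/r)(r-1)\leq 4n$.

  For $R\notin\cS$, call \emph{load} of $R$ the number of members of
  $\cR$ meeting its first cell $C_0$. Fix $R$, condition on
  $R\notin\cS$, and take a vertical line $V$ through $R$, so close to
  its left side that it passes through $C_0$ whatever $\cS$ is. First
  reveal which rectangles meeting $V$ are sampled. This determines the
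  $y$-range $J$ of $C_0$, and on average at most $1+2(r-1)$ of these
  rectangles meet $C_0$. Next list the rectangles to the right of $V$
  whose $y$-range meets $J$, in the order of their left sides. The cell
  $C_0$ cannot extend beyond the left side of the first sampled one, so
  on average at most $r-1$ of them meet $C_0$. The same holds to the
  left of $V$. The expected load of $R$ is thus at most $4r$.

  By Markov's inequality, there is a sample with $|\cS|\leq 4n/r$, total
  word length at most $16n$, and total load at most $16rn$. Discard the
  members of $\cS$, the rectangles with a word longer than $64$, and
  those with a load above $64r$. Each of these three sets has at most
  $n/4$ elements, so at least $n/4$ rectangles remain. They form
  classes of at most $64r$ members, and by Lemma~\ref{lem:classes}
  there are at most $13\cdot 2^{65}n/r$ such classes. Those with fewer
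  than $K^2$ members contain at most $n/8$ rectangles in all. Hence at
  least $n/(512r)$ classes have $K^2$ members or more. By
  Lemma~\ref{lem:classes} again, we can greedily select a fraction at
  least $65^{-2}2^{-65}$ of them with pairwise disjoint boxes.

  Among $K^2$ intervals, either $K$ are pairwise disjoint or $K$ have a
  common point. So each selected class contains $K$ rectangles with
  disjoint $x$-ranges, or $K$ rectangles meeting a common vertical
  line, which then have disjoint $y$-ranges. One of the two cases occurs
  for at least half of the selected classes, and gives the required
  system.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extracting a guillotine family from a system of rows}
\label{sec:extract}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Cut a packing into few fragments}
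A \emph{cutting} starts from the region $Z_0$ and repeatedly divides a
region in two by a horizontal or vertical segment, called a \emph{cut}.
The next lemma is a form of the results of~\cite{PY92,dAF}. We include
a proof because we need a bound for each individual rectangle.

\begin{lemma}\label{lem:bsp}
  Any packing in $Z_0$, generic or not, admits a cutting in which each
  final region meets at most one member, and each member is met by at
  most $6$ vertical cuts and at most $6$ horizontal cuts.
\end{lemma}

\begin{proof}
  Let $P$ be a member meeting a region $Z$. Say that $P$
  \emph{overflows} $Z$ on a given side if it extends strictly beyond
  that side, and that $P$ \emph{spans} $Z$ horizontally (vertically) if
  its $x$-range ($y$-range) contains that of $Z$. Call $Z$
  \emph{$x$-clear} if no two distinct members, one overflowing on the
  left and the other on the right, have intersecting $x$-ranges; define
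  \emph{$y$-clear} symmetrically. A vertical cut preserves being
  $y$-clear, a horizontal cut preserves being $x$-clear, and a cut
  meeting no member preserves both. We maintain the invariant that each
  region is $x$-clear or $y$-clear, which holds for $Z_0$.

  Let $Z$ meet at least two members. If a member spans $Z$ in some
  direction, then one of its sides runs across $Z$, and we cut along
  it; this cut meets no member. Otherwise assume, by symmetry, that $Z$
  is $x$-clear. We perform the following \emph{vertical round}.

  Let $a$ be the largest right end of a member overflowing on the left,
  or the left end of $Z$ if there is none. Define $b$ symmetrically, so
  that $a\leq b$. Set $x_0=a$ and, as long as $x_i<b$, let $x_{i+1}$ be
  the largest $x\in(x_i,b]$ such that the slab of $Z$ between $x_i$ and
  $x$ is $y$-clear. This is well defined, since the members meeting a
  thin enough slab span it horizontally and so have disjoint
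  $y$-ranges. Each $x_{i+1}$ is $b$ or the left end of a member, so the
  sequence reaches $b$.

  If $x_{i+1}<b$, no member $P$ meeting $Z$ has both $x_i$ and $x_{i+1}$
  in its $x$-range. Indeed, $P$ would span a slightly wider slab, which
  is not $y$-clear. Two distinct members meeting this slab then have
  intersecting $y$-ranges that together cover that of $Z$. This is
  impossible, as the $y$-range of $P$ is disjoint from that of every
  other member meeting the slab.

  Cut $Z$ at all the $x_i$ interior to its $x$-range. Each member is
  met by at most two of these cuts, and members overflowing on the left
  or on the right are met by none. The slabs between consecutive $x_i$
  are $y$-clear. The slab to the left of $a$, if any, is spanned by the
  member defining $a$, and we cut it along those horizontal sides of
  this member that run across it. These cuts meet no member. Each
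  resulting part lies inside that member, or has a horizontal side on
  which nothing overflows, so it is $y$-clear. The slab to the right of
  $b$ is treated likewise. Finally, if no $x_i$ is interior, then $Z$ is
  $y$-clear and nothing overflows on the left or on the right. In this
  case the round consists of one cut, along the line through any
  vertical side of a member that enters $Z$.

  The invariant is preserved. All cuts lie on lines through sides of
  members, so the process ends. A member met during a vertical round
  overflows, on the left or on the right, every later subregion that it
  meets, and so no vertical round meets it in these subregions. The
  same holds for horizontal rounds. Hence the first round meeting a
  member divides it by at most two cuts into at most three fragments,
  and each fragment then receives at most two cuts, in the other
  direction.
\end{proof}

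\subsection{Merge the rows}

\begin{proposition}\label{prop:merge}
  Let $r\geq 1$. If $\cR$ contains a system of $N$ rows of size $m$,
  then it contains a system of at most $15N/r$ rows of size at least
  \[
    m-6\,g(\cR)-540\,N(1+\ln r).
  \]
\end{proposition}

The rest of this subsection proves the proposition; we may assume
$N\geq 1$. Let $\cB$ be the packing formed by the boxes of the rows.
Give the boxes independent uniform times $\tau(B)\in[0,1]$, and let
$\cS$ be the set of boxes of time at most $1/r$. From each corner of each
$B\in\cB$, draw a vertical ray away from $B$, until it reaches the
boundary of $Z_0$ or a box of time at most $\max(\tau(B),1/r)$. For
$B\in\cS$ these are the rays of the frame of $\cS$.

Let $X$ be the number of pairs formed by a ray and a box that it
crosses. Given $\tau(B)$, a ray from $B$ crosses on average at most
$1/\max(\tau(B),1/r)$ boxes, so
\[
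  \mathbb{E}X ~\leq~ 4N\int_0^1\frac{d\tau}{\max(\tau,1/r)}
  ~=~ 4N(1+\ln r).
\]
By Markov's inequality we can fix distinct times such that
$|\cS|\leq 3N/r$ and $X\leq 12N(1+\ln r)$.

Call \emph{tiles} the members of $\cS$ and the cells of its frame;
there are $4|\cS|+1$ of them. Delete from the rows the rectangles met
by a ray, at most $6X$ in all. Each remaining rectangle lies in a tile.
Since intervals covering each point at most $6$ times can be
partitioned into $6$ families of disjoint intervals, we can label the
remaining rectangles by $1,\ldots,6$ so that rectangles with the same
row and the same label have disjoint $x$-ranges.

\begin{claim}\label{claim:tile}
  The remaining rectangles with a given label in a given tile form a
  guillotine family.
\end{claim}

\begin{proof}
  Let $\cF$ consist of at least two of them, and let $Z$ be the box of
  $\cF$. If $\cF$ lies in one row, it is split by a vertical line.
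  Otherwise the tile is a cell, so $Z$ meets no member of $\cS$. Let $B$
  be the box of smallest time among those of $\cB$ that meet $Z$.

  Suppose that the line through a vertical side of $B$ meets $Z$. The
  two rays extending this side stop only at earlier boxes or at the
  boundary of $Z_0$, hence not inside $Z$. Within $Z$, the line is thus
  covered by the side and its rays, and it meets no member of $\cF$. If
  there is no such vertical side, then $B$ spans $Z$ horizontally. As
  $Z\not\subseteq B$, a horizontal side of $B$ runs across $Z$, and it
  meets no member of $\cF$. In both cases we have an axis-parallel line
  that meets the box of $\cF$ and no member, so it splits $\cF$.
\end{proof}

Now apply Lemma~\ref{lem:bsp} to the tiles, making no cut if
$\cS=\emptyset$. The remaining rectangles are of three kinds.
\begin{itemize}
\item \emph{Those met by no cut.} Consider at least two of them, with a
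  common label. Either they lie in one final region, hence in one tile,
  and Claim~\ref{claim:tile} applies; or the first cut that separates
  two of them splits them. So each label gives a guillotine family, and
  there are at most $6\,g(\cR)$ rectangles of this kind.
\item \emph{Those met by a vertical cut.} At most $N+X$ pairs consist
  of a box of $\cB$ and a tile meeting it. For each pair, at most $6$
  vertical cuts meet the tile, and each of them meets at most $6$
  members of the row. This gives at most $36(N+X)$ rectangles.
\item \emph{The others, which are met by a horizontal cut.} In a given
  tile they are all met by at most $6$ horizontal lines. Disjoint
  rectangles meeting one horizontal line have disjoint $x$-ranges, so
  these rectangles, if any, form a row whose box lies in the tile.
\end{itemize}
The rectangles of the third kind form the new system. It is empty if
$\cS=\emptyset$, and otherwise it has at most
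$4|\cS|+1\leq 5|\cS|\leq 15N/r$ rows. Since
$6X+36(N+X)\leq 540N(1+\ln r)$, Proposition~\ref{prop:merge} is proved.

\subsection{Iterate}
Apply Proposition~\ref{prop:rows} with $K=10^4$. For $n$ large enough
it gives a system of $N_0\geq\varepsilon n$ rows, of size $10^4N_0$. Let
$a_0=1$ and $a_{j+1}=a_j\,e^{\sqrt{a_j}}$. Given a system of at most
$N_0/a_j$ rows, Proposition~\ref{prop:merge} with
$r=15\,e^{\sqrt{a_j}}$ yields one of at most $N_0/a_{j+1}$ rows. As
$1+\ln r\leq 5\sqrt{a_j}$, the size decreases by at most
\[
  6\,g(\cR)+2700\,N_0/\sqrt{a_j}.
\]
We have $a_j\geq e^j$, so that $\sum_j a_j^{-1/2}<3$. Moreover, the
numbers $u_j=\sqrt{a_j}/2$ satisfy $u_{j+1}=u_je^{u_j}$ and
$u_2\geq 1$, hence $u_{j+1}\geq 2^{u_j}$ for $j\geq 2$. For
$J=\log^* n+2$ we get $a_J>n\geq N_0$, so the system is empty after $J$
steps. Therefore
\[
  10^4N_0 ~\leq~ 6J\,g(\cR)+8100\,N_0,
  \qquad\text{whence}\qquad
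  g(\cR)~\geq~\frac{\varepsilon n}{\log^* n+2}.
\]
Small values of $n$ are covered by $g(\cR)\geq 1$. This proves the lower
bound in Theorem~\ref{theo:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The extremal construction}\label{sec:construct}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix an integer $k\geq 3$, and let $v=2+2/k$ and $\lambda=6k+1$. The
construction stretches packings in a non-linear way, which does not
preserve slanted lines. For this reason we prescribe the horizontal
structure first, and choose the heights afterwards.

A \emph{pattern} of \emph{width} $m$ and \emph{size} $n$ is a list of
$n$ non-empty intervals of $\{1,\ldots,m\}$; the integers $1,\ldots,m$
are the \emph{columns}. Given abscissas $\xi_0<\cdots<\xi_m$, a
\emph{realization} is a packing having, for each interval
$\{a,\ldots,b\}$ of the list, one rectangle of $x$-range
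$(\xi_{a-1},\xi_b)$. This rectangle is said to \emph{cover} the columns
$a,\ldots,b$. For a subfamily $\cF$, let $c(\cF)$ be the number of
columns covered by at least one member. We are interested in two
properties of a realization.

\begin{property}\label{prop:sep}
  Each separable subfamily $\cF$ satisfies $|\cF|\leq v\,c(\cF)$.
\end{property}

\begin{property}\label{prop:bundle}
  The rectangles are partitioned into \emph{bundles}, each made of at
  least $k$ rectangles that have the same $y$-range and stand side by
  side without gaps.
\end{property}

\noindent{\bf Definition.} A pattern is \emph{admissible} if its width
is a multiple of $k$ and if, for every choice of the abscissas, it has
a realization satisfying Properties~\ref{prop:sep}
and~\ref{prop:bundle}.

\medskip

For instance, the $k$ singletons of $\{1,\ldots,k\}$ form an admissible
pattern. Both properties are preserved by reflections and by affine
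changes of the ordinate. So an admissible pattern can also be realized
with its columns in reverse order, and inside any prescribed horizontal
strip. In this section we prove the following.

\begin{proposition}\label{prop:step}
  If there is an admissible pattern of width $m$ and size $n$, then
  there is one of width $m'=2k\lambda^m vm$ and size $n'$, where
  \[
    \frac{n'}{m'} ~=~ \Bigl(1-\frac1k\Bigr)
    \Bigl(\frac2v\cdot\frac nm+1\Bigr).
  \]
\end{proposition}

\subsection{Place the posts and the copies}
Set $q=vm$, which is an integer, $d_i=\lambda^i$ for $0\leq i\leq m$,
and $M=2(k-1)d_m$. The $m'=2kd_mq$ new columns are grouped into
\emph{blocks} of $q$ consecutive columns, numbered from $1-d_m$ to
$M+d_m$. For each \emph{index} $j\in\{1,\ldots,M\}$, the new pattern
contains:
\begin{itemize}
\item $q$ \emph{posts}, which are the singletons of block $j$;
\item a \emph{right copy} of the old pattern, in which column $i$ is
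  replaced by the blocks $j+d_{i-1},\ldots,j+d_i-1$;
\item a \emph{left copy}, in reverse order, in which column $i$ is
  replaced by the blocks $j-d_i+1,\ldots,j-d_{i-1}$.
\end{itemize}
The size is $n'=M(2n+q)$, which gives the announced ratio.

\subsection{Choose the heights}
Let abscissas be given for the new pattern. Write $\Lambda$ for the
total width and $\eta$ for the smallest width of a column, and set
$\Gamma=2\Lambda/\eta\geq 2$ and $H=\Gamma^{M+1}$. The posts of index
$j$ receive the $y$-range
\[
  \bigl(-H-\Gamma^{M+1-j},\;H+\Gamma^j\bigr).
\]
Each copy inherits abscissas from the new pattern. We realize it with
Properties~\ref{prop:sep} and~\ref{prop:bundle} (relative to its $m$ old
columns), inside the strip of ordinates
\[
  \begin{array}{ll}
  \bigl(H+\Gamma^{j-1},\;H+2\Gamma^{j-1}\bigr) &
  \text{for the left copy of index } j,\\[3pt]
  \bigl(-H-2\Gamma^{M-j},\;-H-\Gamma^{M-j}\bigr) &
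  \text{for the right copy of index } j.
  \end{array}
\]
These strips are pairwise disjoint. The left copy of index $j$ uses
only blocks before $j$, and lies above their posts; the right copy uses
only blocks after $j$, and lies below their posts. So we obtain a
packing. It satisfies Property~\ref{prop:bundle}, as the $q\geq k$ posts
of each index form a bundle.

\subsection{Locate the windmills}
Let $\cF$ be a separable subfamily of this packing. Fix an old column
$i$, and write $d=d_{i-1}$ and $D=d_i$. Let $A_i$ (respectively $B_i$)
be the set of indices whose left (respectively right) copy contains a
member of $\cF$ covering the old column $i$. Let $t_j$ be the number of
posts of index $j$ in $\cF$. Call an index $j$ \emph{full} if
$j\in A_i\cap B_i$ and $t_j>0$.

\begin{figure}[ht]
  \centering
  \begin{tikzpicture}[scale=.75]
    \draw[fill=gray!45] (1,0) rectangle (1.4,3);
    \draw[fill=gray!45] (3,.9) rectangle (3.4,3.3);
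    \draw[fill=gray!45] (5,1.2) rectangle (5.4,4.2);
    \draw[fill=gray!10] (.3,3.6) rectangle (4,3.85);
    \draw[fill=gray!10] (2.4,.35) rectangle (6.1,.6);
    \node at (.55,2.1) {$P_1$};
    \node at (2.55,2.1) {$P_2$};
    \node at (4.55,2.1) {$P_3$};
    \node at (-.1,3.72) {$U$};
    \node at (6.5,.47) {$L$};
  \end{tikzpicture}
  \caption{The five rectangles of Lemma~\ref{lem:windmill} (heights are
  not to scale).}
  \label{fig:windmill}
\end{figure}

\begin{lemma}\label{lem:windmill}
  There are no full indices $j_1<j_2<j_3$ such that $j_2-j_1>d$,
  $j_3-j_2>d$ and $j_3-j_1\leq D-2$.
\end{lemma}

\begin{proof}
  Suppose there are, and let $P_1,P_2,P_3\in\cF$ be posts with these
  indices. The left copy of index $j_3$ provides a rectangle $U\in\cF$
  that covers the blocks $j_1-1,\ldots,j_2+1$. The right copy of index
  $j_1$ provides $L\in\cF$ that covers the blocks $j_2-1,\ldots,j_3+1$,
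  see Figure~\ref{fig:windmill}. Let $\Delta$ be a line meeting none of
  these five rectangles. We show that they all lie on the same side of
  $\Delta$, which contradicts the separability of $\cF$.

  Suppose that $\Delta$ separates $P_1$ from $P_2$. At the heights $-H$
  and $H$ it passes between them, hence within the blocks
  $j_1,\ldots,j_2$. From height $H$ to height $H+\Gamma^M$, its abscissa
  then varies by at most $\Lambda\Gamma^M/(2H)<\eta$, so it stays
  within the blocks $j_1-1,\ldots,j_2+1$. Thus $\Delta$ meets $U$, which
  is excluded. In the same way, $\Delta$ would meet $L$ if it separated
  $P_2$ from $P_3$. So the three posts lie in one closed half-plane
  $\Pi$ bounded by $\Delta$.

  Take $x_1,x_2,x_3$ in the $x$-ranges of the three posts. Then
  $x_2-x_1\geq\eta$ and $x_3-x_1\leq\Lambda$. The segment from $(x_1,H)$
  to $(x_3,H+\Gamma^{j_3})$ lies in $\Pi$, and its height at abscissa
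  $x_2$ is at least
  \[
    H+\Gamma^{j_3}\eta/\Lambda ~=~ H+2\Gamma^{j_3-1}.
  \]
  Since $(x_2,0)\in\Pi$, it follows that $\Pi$ contains a vertical
  segment, of abscissa $x_2$, going through the whole strip of $U$. So
  $U$ meets $\Pi$; as it does not meet $\Delta$, it lies in $\Pi$.
  Symmetrically, $L$ lies in $\Pi$.
\end{proof}

\subsection{Count the saved rectangles}
The members of $\cF$ in any one copy form a separable family. Applying
Property~\ref{prop:sep} in each copy, and using $v=q/m$, we get
\begin{equation}\label{eq:sum}
  |\cF| ~\leq~ \sum_{j}t_j+v\sum_{i=1}^m\bigl(|A_i|+|B_i|\bigr)
  ~=~ \frac1m\sum_{i=1}^m W_i,
  \qquad W_i=\sum_j t_j+q|A_i|+q|B_i|.
\end{equation}
We bound $W_i$ for the column $i$ fixed above. Let $Y$ be the set of
blocks that replace column $i$ in the left copies indexed by $A_i$ and
in the right copies indexed by $B_i$. All columns of these blocks are
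covered by $\cF$, so
\begin{equation}\label{eq:cols}
  c(\cF) ~\geq~ q|Y|+\sum_{j\notin Y}t_j .
\end{equation}
Each maximal interval of $Y$ has at least $D-d$ elements, which has two
consequences.
\begin{itemize}
\item Each index in $A_i\cup B_i$ is within distance $d$ of $Y$. Hence
  at most $2d|Y|/(D-d)$ such indices lie outside $Y$.
\item The set $Y$ is covered by at most $2|Y|/(D-d)$ intervals of $D-d$
  integers. By Lemma~\ref{lem:windmill}, a full index in such an
  interval is within distance $d$ of the first or of the last full index
  of the interval, which leaves at most $2d+2\leq 4d$ possibilities.
  Hence $Y$ contains at most $8d|Y|/(D-d)$ full indices.
\end{itemize}
An index in $Y$ contributes at most $2q$ to $W_i$ if it is not full, and
at most $3q$ if it is. An index $j\notin Y$ contributes $t_j$, plus at
most $2q$ if it belongs to $A_i\cup B_i$. Since $d/(D-d)=1/(6k)$, we
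obtain from~\eqref{eq:cols}
\[
  W_i ~\leq~ \Bigl(2+\frac{12\,d}{D-d}\Bigr)q|Y|+\sum_{j\notin Y}t_j
  ~\leq~ v\,c(\cF).
\]
With~\eqref{eq:sum} this gives Property~\ref{prop:sep}. So the new
pattern is admissible, and Proposition~\ref{prop:step} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Specialization to floorplans}\label{sec:floor}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now repeat the construction $k$ times. Because the rectangles come
in bundles, the empty space can then be filled with comparatively few
additional rectangles.

\begin{proposition}\label{prop:floor}
  For each $k\geq 3$ there is a floorplan $\cR$ with $N$ rectangles such
  that $s(\cR)\leq 16N/k$ and $\log^* N\leq 4k$.
\end{proposition}

\begin{proof}
  Start from the pattern made of $k$ singletons, and apply
  Proposition~\ref{prop:step} $k$ times. At each step the ratio $\delta$
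  of size to width is replaced by a ratio $\delta'$ with
  \[
    \Bigl(1-\frac2k\Bigr)\delta+1-\frac1k ~\leq~ \delta' ~\leq~ \delta+1 .
  \]
  The final width $m$ and size $n$ therefore satisfy
  \[
    \frac k4 ~\leq~ \frac{k-1}{2}\Bigl(1-\Bigl(1-\frac2k\Bigr)^{k}\Bigr)
    ~\leq~ \frac nm ~\leq~ k+1 .
  \]
  Take a realization with Properties~\ref{prop:sep}
  and~\ref{prop:bundle}. Its separable subfamilies have at most
  $vm\leq 12n/k$ members.

  The boxes of the bundles form a packing of at most $n/k$ rectangles.
  If this packing is generic, the cells of its frame complete it into a
  floorplan, and there are at most $3n/k+1$ of them by
  Property~\ref{prop:frame}. In general, shrink the boxes to generic ones
  by amounts tending to $0$, pass to a subsequence along which all cells
  converge, and keep the non-degenerate limits; the same bound holds.
  Adding these at most $3n/k+1\leq 4n/k$ rectangles to the realization
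  gives a floorplan $\cR$ with $N$ rectangles, where $n\leq N\leq 3n$ and
  $s(\cR)\leq 16n/k$.

  Finally, one step turns a width $w\geq k$ into a width at most
  $6w^2(7w)^w\leq 2^{2^{2^w}}$, so $\log^* m\leq\log^* k+3k\leq 4k-1$.
  Since $N\leq 3(k+1)m\leq 2^m$, we have $\log^* N\leq 4k$.
\end{proof}

Now let $n$ be any integer with $\log^* n\geq 15$, and apply
Proposition~\ref{prop:floor} with $k=\lfloor(\log^* n)/5\rfloor$. Then
$\log^* N<\log^* n-1$, so $N<\log_2 n$. Place $\lfloor n/N\rfloor$
translates of the floorplan side by side, followed by fewer than $N$
rectangles of the same height as the floorplan, so as to get a
floorplan with exactly $n$ rectangles. A separable subfamily induces a
separable subfamily in each translate, hence it has at most
\[
  \frac{16\,n}{k}+\log_2 n ~=~ O\Bigl(\frac{n}{\log^* n}\Bigr)
\]
members. When $\log^* n<15$ the bound of Theorem~\ref{theo:floor} is
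trivial for $C\geq 15$. This proves Theorem~\ref{theo:floor}, and with
it the upper bound in Theorem~\ref{theo:main}.

\end{document}
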